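\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\eps{\varepsilon}
\def\qed{\hfill\rule{.2cm}{.2cm}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\1{{\mathbf 1}}
\def\o{\omega}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\pf}[1]{\medskip\noindent{\it Proof#1.}\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Einstein relation and Edwards--Wilkinson limit for the Glauber dynamics of lozenge tilings}
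\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the single-flip Glauber dynamics on lozenge tilings of the plane, started from an ergodic Gibbs measure of arbitrary non-extremal slope. We prove an Einstein relation: long waves relax at a rate equal to the stiffness of the surface times its Green--Kubo diffusivity, and this diffusivity is also the mobility under a weak force. We deduce that the height function converges, under diffusive scaling, to the additive stochastic heat equation. This confirms a prediction of Spohn and of Henley, and it holds for all positive local reversible flip rates. The proof compares a mean displacement on the critical scale with its value at infinite time, a plan similar to that of \cite{GMP}. Its main ingredients are a Perron--Frobenius theorem for one-forms and an identity for tower moves.
\end{abstract}

\section{Introduction}

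A lozenge tiling of the plane is the picture of a stack of unit cubes, and therefore of a discrete surface in three dimensions. Its Glauber dynamics adds and removes cubes one at a time, wherever the surface allows it. This is how a tilted interface of the three-dimensional Ising model moves at zero temperature. The generator is also, up to its sign, the Hamiltonian of the quantum dimer model on the honeycomb lattice at the Rokhsar--Kivelson point.

The equilibrium states are well understood. Each non-extremal slope carries a unique ergodic Gibbs measure \cite{Sh,KOS}. Its height fluctuations converge to a Gaussian free field whose covariance is the inverse of an explicit quadratic form $\sigma$, the {\it stiffness} \cite{Ke08,Ke09}.

For the dynamics, the prediction goes back to H.~Spohn \cite{Sp} and, for dimers, to C.~Henley \cite{He}. On the diffusive scale, and under a weak force $f$, the height should obey the Edwards--Wilkinson equation
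\begin{equation}\label{EW}
\partial_tH=\mu\,\big(\sigma(\partial)H+f\big)+\sqrt{2\mu}\;\xi ,
\end{equation}
where $\xi$ is a space-time white noise and $\mu>0$ is given by a Green--Kubo formula. A single constant governs the noise, the response to the force and the speed of relaxation. This is the Einstein relation for an interface. We refer to \cite{To18} for a survey.

For real-valued heights with Langevin dynamics and a uniformly convex potential, the hydrodynamic limit was obtained in \cite{FS} and the equilibrium fluctuations in \cite{GOS}. For the Glauber dynamics of tilings, the available results concern the order of magnitude of the mixing time, which is the square of the size of the domain up to subpolynomial factors \cite{CMT,LT23}. They do not identify a limit equation. B.~Laslier and F.~Toninelli \cite{LT18} derived a hydrodynamic equation for a different, non-local dynamics, which moves whole towers of cubes \cite{LRS,Wi} and satisfies a gradient condition. A Green--Kubo formula for a related dynamics of the bead model appears in \cite{CGT}. To our knowledge, (\ref{EW}) has remained open for single flips. That dynamics is not of gradient type. The standard way to treat such dynamics is Varadhan's description of closed forms, see \cite[Chapter 7]{KL}, whose proof uses a sharp spectral gap and strong spatial mixing. Tilings have hard constraints and correlations that decay only polynomially.

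Here we prove (\ref{EW}), for every non-extremal slope and all positive local reversible flip rates. The result is about fluctuations around a flat surface and about forces on the same scale. We do not obtain the nonlinear hydrodynamic equation, nor the long-time velocity under a fixed constant force.

Our use of Girsanov's formula on the critical scale follows N.~Gantert, P.~Mathieu and A.~Piatnitski \cite{GMP}, whose plan resembles ours; see \cite{BX} for a quantitative form of their theorem. They obtain the Einstein relation for a diffusion in a random environment by evaluating one mean displacement twice. On the critical scale, where the perturbation and the diffusion balance, Girsanov's formula and homogenization express it through the diffusivity, as in \cite{LR}. A renewal estimate, uniform in the small parameter, then shows that this scale already sees the long-time value. In our problem the small parameter is the wave vector $k$ of the force, and the critical scale is $|k|^2t=\alpha$. We compute the mean displacement on that scale, prove that it approaches its value at infinite time as $\alpha\to\infty$, uniformly in small $k$ along three directions, and equate the two expressions.

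In Section \ref{s:gir}, Girsanov's formula writes the mean displacement in terms of an operator on one-forms, which describes the tiling seen from a flippable site. This is a discrete counterpart of the Helffer--Sj\"ostrand representation \cite{HS,NS,GOS}, and it comes with a Bochner identity of the kind used in \cite{BCDP}. Section \ref{s:crit} treats the critical scale. The main new observation is that the operator has off-diagonal terms of one sign, so that its kernel has dimension at most one. This replaces Varadhan's theorem and needs neither a spectral gap nor mixing. In Section \ref{s:tower} the tower moves of \cite{LRS,Wi} play a role similar to that of the regeneration times of \cite{GMP}. The theorems are proved in Section \ref{s:proof} and extended to general rates in Section \ref{s:ext}.

\section{Model and statement of the theorems}\label{s:model}

\subsection{Tilings and their Gibbs measures}

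Let $e_1=(1,0)$, $e_2=(0,1)$ and $e_3=(-1,-1)$. Joining $x$ to $x\pm e_i$ turns $\Z^2$ into the triangular lattice. We write $\Lambda_x$ for the set formed by $x$ and its six neighbours. A {\it height function} is a map $h:\Z^2\to\R$ such that
$$\eta_i(x):=\tfrac13-h(x+e_i)+h(x)\in\{0,1\}\qquad\hbox{for all $x$ and $i$.}$$
The edge $(x,x+e_i)$ is {\it occupied} if $\eta_i(x)=1$. Every triangle has exactly one occupied edge, and erasing these edges gives a lozenge tiling. The tiling $\eta$ determines $h$ up to a constant. We set $(\tau_x\eta)_i(y)=\eta_i(x+y)$ and $\tau_xG=G\circ\tau_x$. A function is {\it local} if it depends on finitely many edges.

The height at $x$ can be raised by one if and only if $U_x=1$, and lowered by one if and only if $D_x=1$, where
$$U_x=\prod_{i=1}^3\eta_i(x-e_i),\qquad D_x=\prod_{i=1}^3\eta_i(x).$$
Let $\eta^x$ be the result of this {\it flip}, with $\eta^x=\eta$ if $U_x=D_x=0$. The map $\eta\mapsto\eta^x$ is an involution that exchanges $U_x$ and $D_x$.

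Fix $\rho_1,\rho_2,\rho_3>0$ with sum one. Let $\nu$ be the ergodic Gibbs measure with these densities of lozenges, and put
$$\sigma(k)=\pi\sum_{i=1}^3\cot(\pi\rho_i)\,(k\cdot e_i)^2,\qquad k\in\R^2 .$$
This positive definite form is the Hessian of the surface tension. Let $\cS$ be the real Schwartz space and $(\cdot,\cdot)$ the scalar product of $L^2(\R^2)$. For $\phi\in\cS$ we write $\hat\phi(k)=\int e^{-ik\cdot x}\phi(x)dx$ and $\phi_\eps(x)=\eps^2\phi(\eps x)$. If $\int\phi=0$, set
$$G_\phi=G^\eps_\phi=\sum_x\phi_\eps(x)\big(h(x)-h(0)-\nu[h(x)-h(0)]\big).$$
We use the following facts, for which see \cite{Ke08,Ke09,KOS,Sh}.

\medskip\noindent{\bf Fact 1:} $\nu$ is ergodic under translations, invariant under every flip, and $\nu[\eta_i(0)]=\rho_i$.

\medskip\noindent{\bf Fact 2:} $(\eta_i(ne_i))_{n\in\Z}$ is the discrete sine process. By Hadamard's inequality, $n$ given edges of this line are all empty with probability at most $(1-\rho_i)^n$.

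\medskip\noindent{\bf Fact 3:} as $\eps\to0$, $G_\phi$ converges in law, and with its second moment, to $H_0(\phi)$, where $H_0$ is the centred Gaussian field with covariance
$$(\phi,\phi')_*=\int\frac{\overline{\hat\phi(k)}\,\hat\phi'(k)}{\sigma(k)}\,\frac{dk}{(2\pi)^2}.$$
Moreover $\sup_{\eps\le1}\|G_\phi\|_{L^2(\nu)}$ is bounded by a Schwartz seminorm of $\phi$.

\medskip
Fact 3 is usually stated for compactly supported $\phi$. The form above follows. Indeed, the uniform boundedness principle and translation invariance give $\sup_\eps\|G_{\partial_j\psi}\|\le C(1+|z|)\|\psi\|_{C^n}$, for some $n$, when $\psi$ is supported within distance $2$ of $z$. Every $\phi\in\cS$ of zero integral is a rapidly convergent sum of such derivatives.

\subsection{Effective diffusivity}

Attach independent Poisson processes $N_x$ of rate one to the sites, and replace $\eta$ by $\eta^x$ when $N_x$ rings. The generator is
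$$LG(\eta)=\sum_x\big(G(\eta^x)-G(\eta)\big).$$
The measure $\nu$ is reversible. We denote by $\P$ the law of the process $(\eta_t)$ started from $\nu$, and by $h_t$ the height function that follows the flips.

\begin{definition}
The {\it effective diffusivity} of the surface is
\begin{equation}\label{mu}
\mu=\lim_{t\to\infty}\frac1{2t}\sum_x\E\big[(h_t(0)-h_0(0))(h_t(x)-h_0(x))\big].
\end{equation}
\end{definition}

The limit exists by Proposition \ref{p:gir}. A variational formula for it is given in Section \ref{s:ext}.

\subsection{Perturbed dynamics}

A {\it force} is a finitely supported function $F:\Z^2\to\R$. Let $\P^F$ be the law of the process, started from $\nu$, in which the rate of raising $h(x)$ is multiplied by $e^{F(x)/2}$ and the rate of lowering it by $e^{-F(x)/2}$. Define
$$\chi_t(x)=\frac d{d\lambda}\Big|_{\lambda=0}\E^{\lambda\1_0}[h_t(x)-h_0(x)],\qquad m(t,k)=\sum_xe^{-ik\cdot x}\chi_t(x).$$
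Thus $m(t,k)$ is the mean displacement that a weak force of wave vector $k$ produces in time $t$, per unit of force.

\subsection{The Einstein relation}

\begin{theorem}\label{t:ein}
We have $\mu>0$, and for all $k\ne0$ and $\alpha>0$,
$$\lim_{\eps\to0}\eps^2\,m(\alpha/\eps^2,\eps k)=\frac{1-e^{-\alpha\mu\sigma(k)}}{\sigma(k)} .$$
\end{theorem}

So a long wave first moves with mobility $\mu$ and then relaxes at rate $\mu\sigma(k)$. The second theorem describes the whole process. Let $\cA=\mu\sigma(\partial)$ be the differential operator with symbol $-\mu\sigma(k)$, and for $\phi\in\cS$ let
$$Y^\eps_t(\phi)=\sum_x\phi_\eps(x)\big(h_{t/\eps^2}(x)-h_0(x)\big).$$

\begin{theorem}\label{t:EW}
Let $f\in C_c^\infty(\R^2)$, possibly zero. Under $\P^{f_\eps}$, for any finite family of test functions $\phi\in\cS$, the processes $Y^\eps(\phi)$ converge jointly in law in Skorokhod space to
\begin{equation}\label{limit}
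Y_t(\phi)=H_0(e^{t\cA}\phi-\phi)+\mu\int_0^t(f,e^{s\cA}\phi)\,ds+\sqrt{2\mu}\int_0^t(e^{(t-s)\cA}\phi,dW_s).
\end{equation}
Here $W$ is a cylindrical Brownian motion on $L^2(\R^2)$, independent of $H_0$. The convergence holds jointly with that of the initial field in Fact 3.
\end{theorem}

In other words, $H_t=H_0+Y_t$ solves (\ref{EW}).

\section{Girsanov transform and one-forms}\label{s:gir}

The goal of this section is the representation of $m(t,k)$ in Proposition \ref{p:gir}.

Let $\cH$ be the space of complex functions in $L^2(\nu)$ that vanish outside $\{U_0=1\}$, and write $U=U_0\in\cH$. All scalar products $\la\cdot,\cdot\ra$ are antilinear in the first variable. For $\zeta\in\cH$ put
$$L_0\zeta(\eta)=\sum_{y\notin\Lambda_0}\big(\zeta(\eta^y)-\zeta(\eta)\big),\qquad T_i\zeta(\eta)=U(\eta)\,\zeta(\tau_{e_i}\eta^0).$$
Flips outside $\Lambda_0$ leave $U$ unchanged, so $L_0$ generates a reversible dynamics on $\{U=1\}$. Local functions form a core for both $L$ and $L_0$ \cite[Section IV.4]{Li}. By Fact 1, $T_i$ is a contraction, with adjoint $T_i^*\zeta(\eta)=U(\eta)\zeta(\tau_{-e_i}\eta^{-e_i})$. Define the self-adjoint operators
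$$M_k=-L_0+2-\sum_{i=1}^3\big(e^{ik\cdot e_i}T_i+e^{-ik\cdot e_i}T_i^*\big).$$
Let $\Pi$ be the orthogonal projection on $\ker M_0$, and $\o^*=\Pi U$.

\begin{proposition}\label{p:gir}
The operators $M_k$ are non-negative and
\begin{equation}\label{mrep}
m(t,k)=\int_0^t\la U,e^{-sM_k}U\ra\,ds .
\end{equation}
The limit (\ref{mu}) exists, and $\mu=\|\o^*\|^2=\la U,\o^*\ra$.
\end{proposition}

We first explain where $M_k$ comes from. A {\it one-form} is a family $\o=(\o_x)_{x\in\Z^2}$, where $\o_x$ vanishes outside $\{U_x=1\}$, such that $\|\o\|^2=\sum_x\nu[|\o_x|^2]<\infty$. It is {\it local} if finitely many components are non-zero and these are local functions. For $a\in\ell^2(\Z^2)$ and $\zeta\in\cH$, let $a\otimes\zeta=(a(x)\tau_x\zeta)_x$. This identifies the space $\cK$ of one-forms with $\ell^2(\Z^2)\otimes\cH$. Set
$$\nabla_xG=U_x\,\big(G(\eta^x)-G(\eta)\big),\qquad \tilde\o_x(\eta)=\o_x(\eta)-\o_x(\eta^x),\qquad\nabla^*\o=-\sum_x\tilde\o_x .$$
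Then $\la\o,\nabla G\ra=\la\nabla^*\o,G\ra$ when $\o$ has finitely many non-zero components. Also $-L=\nabla^*\nabla$, and the Dirichlet form of $L$ is $\|\nabla G\|^2$. Define $M$ on $\cK$ by setting, on $\{U_x=1\}$,
$$(M\o)_x=2\o_x-\sum_{i=1}^3\big(\o_{x+e_i}(\eta^x)+\o_{x-e_i}(\eta^{x-e_i})\big)-\sum_{y\notin\Lambda_x}\big(\o_x(\eta^y)-\o_x\big).$$
It is a bounded symmetric perturbation of $-\mathrm{Id}\otimes L_0$. Hence it is self-adjoint, with the local forms as a core. The Fourier transform $\hat a(k)=\sum_xe^{-ik\cdot x}a(x)$ turns $M$ into multiplication by $M_k$. In particular, for bounded $\theta$,
\begin{equation}\label{fourier}
\la a\otimes\zeta,\theta(M)\,a'\otimes\zeta'\ra=\int_{[-\pi,\pi]^2}\overline{\hat a(k)}\,\hat a'(k)\,\la\zeta,\theta(M_k)\zeta'\ra\,\frac{dk}{(2\pi)^2}.
\end{equation}

\begin{lemma}\label{l:boch}
(i) $M\ge0$.\\
(ii) $M\o=\nabla\nabla^*\o$ if $\o=\nabla G$ with $G$ local, or if $\o=a\otimes U$ with $a$ finitely supported. For every local form, $\nabla^*M\o=-L\nabla^*\o$.\\
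(iii) If $G$ is in the domain of the Dirichlet form and $\lambda,t>0$, then
$$\nabla(\lambda-L)^{-1}G=(\lambda+M)^{-1}\nabla G,\qquad\nabla e^{tL}G=e^{-tM}\nabla G .$$
\end{lemma}

\pf{} Let $\o$ be real and local, and suppose $U_x(\eta)=1$. Then
$$\nabla_x\nabla^*\o=\sum_y\big(\tilde\o_y(\eta)-\tilde\o_y(\eta^x)\big).$$
The term $y=x$ equals $2\o_x$. The six sides of the hexagon around $x$ are empty both in $\eta$ and in $\eta^x$. Hence in both tilings $x+e_i$ cannot be lowered and $x-e_i$ cannot be raised. Moreover $x+e_i$ cannot be raised in $\eta$, and $x-e_i$ cannot be lowered in $\eta^x$. So the neighbours contribute $-\o_{x+e_i}(\eta^x)$ and $-\o_{x-e_i}(\eta^{x-e_i})$. Therefore
\begin{equation}\label{boch}
(M\o)_x-\nabla_x\nabla^*\o=U_x\sum_{y\notin\Lambda_x}C_{xy},
\end{equation}
where
$$C_{xy}(\eta)=\tilde\o_x(\eta)+\tilde\o_y(\eta^x)-\tilde\o_x(\eta^y)-\tilde\o_y(\eta).$$
For $y\notin\Lambda_x$ the flips at $x$ and $y$ commute, and $C_{xy}$ changes sign under each of them. Also $C_{yx}=-C_{xy}$. Using these three symmetries in turn, we get
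$$\la\o,M\o\ra=\|\nabla^*\o\|^2+\frac18\sum_x\sum_{y\notin\Lambda_x}\nu[C_{xy}^2].$$
This proves (i). For the two kinds of forms in (ii), $C_{xy}=0$. In particular $M\nabla G=-\nabla LG$ for local $G$, and taking adjoints gives the last claim of (ii).

For (iii), let $R=(\lambda-L)^{-1}G$. For every local form $\o$,
$$\la\nabla R,(\lambda+M)\o\ra=\la R,(\lambda-L)\nabla^*\o\ra=\la\nabla G,\o\ra .$$
The local forms are a core, so $\nabla R=(\lambda+M)^{-1}\nabla G$. The statement for semigroups follows from $e^{tL}=\lim_n(1-tL/n)^{-n}$. \qed

\pf{ of Proposition \ref{p:gir}} Lemma \ref{l:boch} gives $M_k\ge0$ for almost every $k$. This extends to all $k$ because $M_k-M_0$ is continuous in norm.

For real and finitely supported $a$, let
$$X_t(a)=\sum_xa(x)(h_t(x)-h_0(x)),\qquad w_a=\sum_xa(x)(U_x-D_x)=-\nabla^*(a\otimes U).$$
Then $\cN_t(a)=X_t(a)-\int_0^tw_a(\eta_s)ds$ is a martingale under $\P$. By Girsanov's formula, the density $Z^F_t$ of $\P^F$ with respect to $\P$ up to time $t$ satisfies, for $|F|\le1$,
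\begin{equation}\label{girs}
\log Z^F_t=\frac12\cN_t(F)-\frac18\int_0^t\sum_xF(x)^2(U_x+D_x)(\eta_s)\,ds+O\Big(t\sum_x|F(x)|^3\Big).
\end{equation}
Under time reversal $X_t(a)$ is odd and $\int_0^tw_{a'}(\eta_s)ds$ is even, so they are orthogonal, as in \cite{DFGW}. Consequently
\begin{equation}\label{chi}
\chi_t(x)=\tfrac12\E[\cN_t(\1_0)X_t(\1_x)]=\tfrac12\E[X_t(\1_0)X_t(\1_x)],
\end{equation}
and
\begin{equation}\label{var}
\E[X_t(a)^2]=2t\|a\otimes U\|^2-2\int_0^t\!\int_0^s\la w_a,e^{uL}w_a\ra\,du\,ds .
\end{equation}
By Lemma \ref{l:boch}, $\la w_a,e^{uL}w_a\ra=\la a\otimes U,Me^{-uM}a\otimes U\ra$. Hence
$$\E[X_t(a)^2]=2\int_0^t\la a\otimes U,e^{-sM}a\otimes U\ra\,ds .$$
Polarization, (\ref{chi}) and (\ref{fourier}) show that the $\chi_t(x)$ are the Fourier coefficients of the right side of (\ref{mrep}). That side is smooth in $k$, so (\ref{mrep}) holds. Finally, the expression in (\ref{mu}) equals $m(t,0)/t$, which tends to $\|\Pi U\|^2$ by the spectral theorem. \qed

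\section{The critical scale}\label{s:crit}

We now let $k\to0$ and $t\to\infty$ with $|k|^2t$ fixed. Only Fact 1 is used in this section.

\begin{proposition}\label{p:crit}
There is a non-negative quadratic form $A$ on $\R^2$ with the following property. For every $k$, and every continuous $\theta$ on $[0,\infty)$ that vanishes at infinity,
\begin{equation}\label{strong}
\theta(\eps^{-2}M_{\eps k})\longrightarrow\theta(A(k))\,\Pi\qquad\hbox{strongly, as }\eps\to0 .
\end{equation}
In particular, for every $\alpha>0$,
\begin{equation}\label{mcrit}
\lim_{\eps\to0}\eps^2m(\alpha/\eps^2,\eps k)=\mu\int_0^\alpha e^{-sA(k)}ds .
\end{equation}
\end{proposition}

The proposition rests on the next lemma, which we prove afterwards.

\begin{lemma}\label{l:PF}
The kernel of $M_0$ has dimension at most one.
\end{lemma}

\pf{ of Proposition \ref{p:crit}} The argument is an operator version of the method of Kipnis and Varadhan \cite{KV}. Write
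$$M_{\eps k}=M_0+\eps B_1+\eps^2B_2+O(\eps^3),$$
where $B_1$ and $B_2$ are bounded and self-adjoint, linear and quadratic in $k$ respectively. We have $M_0+M_{2\eps k}=2M_{\eps k}+O(\eps^2)$ and $M_{2\eps k}\ge0$. Hence
$$M_0\le2M_{\eps k}+C\eps^2 .$$
Fix $\lambda>0$ and $\zeta\in\cH$, and let $\zeta_\eps=(\lambda+\eps^{-2}M_{\eps k})^{-1}\zeta$. Then $\zeta_\eps$ is bounded and $\la\zeta_\eps,M_{\eps k}\zeta_\eps\ra\le C\eps^2$, so that
\begin{equation}\label{apriori}
\|M_0^{1/2}\zeta_\eps\|\le C\eps .
\end{equation}
Every weak limit point of $\zeta_\eps$ therefore lies in $\ker M_0$. If this kernel is trivial, then $\zeta_\eps$ tends weakly to $0$ and we set $A=0$.

Otherwise the kernel is spanned by a unit vector $\psi$. For $v$ in the domain of $M_0$,
\begin{equation}\label{test}
M_{\eps k}(\psi+\eps v)=\eps(B_1\psi+M_0v)+\eps^2(B_2\psi+B_1v)+O(\eps^3).
\end{equation}
Take the scalar product with $\psi+\eps v$. The result is non-negative for both signs of $\eps$. This gives $\la\psi,B_1\psi\ra=0$ and
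$$\la v,M_0v\ra+2\,\mathrm{Re}\la v,B_1\psi\ra+\la\psi,B_2\psi\ra\ge0 .$$
Thus $|\la v,B_1\psi\ra|^2\le\la\psi,B_2\psi\ra\,\|M_0^{1/2}v\|^2$. It follows that $B_1\psi=M_0^{1/2}b$ for a unique $b\perp\psi$, which is linear in $k$ and satisfies $\|b\|^2\le\la\psi,B_2\psi\ra$. Put
$$A(k)=\la\psi,B_2\psi\ra-\|b\|^2 .$$

Let $\beta\psi$ be a weak limit point of $\zeta_\eps$. Test the equation for $\zeta_\eps$ against $\psi+\eps v$ and use (\ref{test}). By (\ref{apriori}),
$$\eps^{-1}|\la B_1\psi+M_0v,\zeta_\eps\ra|\le C\|b+M_0^{1/2}v\| .$$
In the limit we find
$$\Big|\la\psi,\zeta\ra-\beta\big(\lambda+\la\psi,B_2\psi\ra+\la M_0^{1/2}v,b\ra\big)\Big|\le C\|b+M_0^{1/2}v\| ,$$
with $C$ independent of $v$. The vectors $M_0^{1/2}v$ are dense in $\psi^\perp$. Letting them tend to $-b$ gives $\beta=\la\psi,\zeta\ra/(\lambda+A(k))$.

So (\ref{strong}) holds in the weak sense for $\theta(y)=(\lambda+y)^{-1}$. These functions span a dense subspace, so it holds weakly for every $\theta$. Applying this to $|\theta|^2$ gives convergence of the norms, hence strong convergence. Formula (\ref{mcrit}) follows from (\ref{mrep}) by dominated convergence. \qed

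\pf{ of Lemma \ref{l:PF}} Let $S=\sum_i(T_i+T_i^*)$, which preserves positivity. The quadratic form of $M_0$ is
$$Q(\zeta)=\frac12\sum_{y\notin\Lambda_0}\nu\big[|\zeta(\eta^y)-\zeta(\eta)|^2\big]+2\|\zeta\|^2-\la\zeta,S\zeta\ra .$$
For real $\zeta$ we have $0\le Q(|\zeta|)\le Q(\zeta)$. So if $\zeta$ is in the kernel, its positive and negative parts are too. It suffices to show that a non-zero $\zeta\ge0$ in the kernel is positive almost everywhere on $\{U=1\}$. Then every real element of the kernel has a strict sign or vanishes, and two non-zero ones cannot be orthogonal.

Test $M_0\zeta=0$ against $U-\zeta_t$, where $\zeta_t=\min(\zeta/t,1)$ and $t>0$. We get
$$\frac12\sum_{y\notin\Lambda_0}\nu\big[(\zeta_t(\eta^y)-\zeta_t(\eta))(\zeta(\eta^y)-\zeta(\eta))\big]+\la U-\zeta_t,S\zeta\ra=2\la U-\zeta_t,\zeta\ra\le2t .$$
All the integrands on the left are non-negative. Let $t\to0$. By Fatou's lemma, almost everywhere on $\{U=1,\zeta=0\}$ we have $S\zeta=0$ and $\zeta(\eta^y)=0$ for all $y\notin\Lambda_0$. The set $\Xi=\{\zeta>0\}$ therefore satisfies the hypothesis of the next lemma, which concludes the proof. \qed

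\begin{lemma}\label{l:irr}
Let $\Xi\subset\{U=1\}$ be measurable. Suppose that for almost every $\eta$ with $U(\eta)=1$:\\
(a) $\1_\Xi(\eta^y)=\1_\Xi(\eta)$ for all $y\notin\Lambda_0$;\\
(b) $\1_\Xi(\tau_{e_i}\eta^0)=\1_\Xi(\eta)$ whenever $U_{e_i}(\eta^0)=1$.\\
Then $\nu(\Xi)$ is $0$ or $\nu[U]$.
\end{lemma}

\pf{} By Fact 1, for almost every $\eta$, (a) and (b) hold at every tiling with $U=1$ that is obtained from $\eta$ by finitely many flips and translations. By the ergodic theorem, we may also assume that its height function $h$ differs by $o(|y|)$ from the linear function with increments $\frac13-\rho_i$. Let $[h]$ be the set of height functions equal to $h$ outside a finite set.

{\sl Step 1.} Any $g,g'\in[h]$ are joined by flips at sites where they differ. Indeed, let $x$ maximize $g$ on the set $\{g>g'\}$. If $g(x+e_i)=g(x)+\frac13$, then $x+e_i$ is not in this set, and $g'(x+e_i)\ge g'(x)+\frac43$, which is impossible. So $g$ can be lowered at $x$. Repeating this, we bring both $g$ and $g'$ down to $\min(g,g')$.

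Suppose that $g\in[h]$ can be raised at $x$. Give the pair $(x,g)$ the colour $\1_\Xi(\tau_x\eta')$, where $\eta'$ is the tiling of $g$. The value $g(x)$ determines $g$ on $\Lambda_x$. By Step 1 and (a), the colour therefore depends only on $(x,g(x))$. We think of this pair as a cube.

{\sl Step 2.} Fix a cube $(x,n)$, with $n\in h(x)+\Z$. Let $d(x,y)$ be the least number of steps $e_1,e_2,e_3$ that lead from $x$ to $y$. The function $p(y)=n+\frac13d(x,y)$ is a height function, the corner of an empty room. It can be raised at $x$, and after that at each $x+e_i$. For a large integer $K$, the height function $q(y)=n+K-\frac13d(y,x)$ is larger than $p$ near $x$. Since every $\rho_i$ is positive, $q<h<p$ outside a finite set. Hence $g=\min(\max(h,q),p)$ belongs to $[h]$ and equals $p$ near $x$.

This shows that every cube has a colour. By (b), it also shows that $(x,n)$ and $(x+e_i,n+\frac13)$ have the same colour. These steps connect all the cubes. Their common colour is a translation invariant function of $\eta$, so it is almost surely constant. \qed

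\begin{remark}\rm
Near the corner of an empty room, $M_0U\le-1$. Hence $\o^*\neq U$ and $\mu<\nu[U]$. The diffusivity is strictly smaller than the bare rate of flips, as expected for a non-gradient dynamics.
\end{remark}

\section{Tower structure}\label{s:tower}

Proposition \ref{p:crit} says nothing about times much longer than $|k|^{-2}$. It does not even exclude that $\mu=0$. The following estimate shows that, in three directions, such times contribute little to the mean displacement.

\begin{proposition}\label{p:tower}
Let $k\ne0$ be orthogonal to one of $e_1,e_2,e_3$. Then $m(\infty,\eps k)=\lim_{t\to\infty}m(t,\eps k)$ is finite for small $\eps>0$, and
\begin{equation}\label{static}
\lim_{\eps\to0}\eps^2m(\infty,\eps k)=\frac1{\sigma(k)},
\end{equation}
\begin{equation}\label{unif}
\lim_{\alpha\to\infty}\limsup_{\eps\to0}\ \eps^2\big|m(\infty,\eps k)-m(\alpha/\eps^2,\eps k)\big|=0 .
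\end{equation}
\end{proposition}

The three indices play the same role, so we treat $e_3$.

\subsection{The tower flow}

Call an occupied edge of direction $e_3$ a {\it bead}. Raising the height at $x$ moves a bead from $(x-e_3,x)$ forward to $(x,x+e_3)$. For a given bead, let $n^+$ and $n^-$ be the largest numbers of steps by which successive flips can move it forward and backward along its line. One step forward changes $(n^+,n^-)$ into $(n^+-1,n^-+1)$. Define
$$J_x=n^+(n^-+1)\quad\hbox{if $(x-e_3,x)$ is a bead,}\qquad J_x=0\quad\hbox{otherwise,}$$
where $n^\pm$ refer to that bead. Then $J_x=\tau_xJ$ with $J=J_0$, and $J$ vanishes outside $\{U=1\}$. By Fact 2, $J\in\cH$.

The number $J$ counts the pairs formed by a starting position behind the origin and a final position ahead of it. Moving the bead back to its starting position preserves $\nu$. Hence $\nu[J]$ is the mean number of allowed forward jumps of a bead, of any length, that pass over the origin. This is the stationary speed of the growth process of \cite{BF,To17}, in which every such jump has rate one. By the theorem of Chhita and Ferrari \cite{CF},
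\begin{equation}\label{speed}
\nu[J]=\frac{\sin(\pi\rho_1)\sin(\pi\rho_2)}{\pi\sin(\pi\rho_3)} .
\end{equation}

Let $\Delta h(x)=\sum_{i=1,2}(h(x+e_i)+h(x-e_i)-2h(x))$, a local function of $\eta$. The next lemma is a local form of an identity used in \cite{LRS,Wi}.

\begin{lemma}\label{l:tower}
There is a constant $C$ such that, for every finite segment $I$ of a line parallel to $e_3$,
$$\Big\|\sum_{x\in I}\Big(J_x(\eta^x)-J_x(\eta)+\tfrac12\Delta h(x)\Big)\Big\|_{L^2(\nu)}\le C .$$
\end{lemma}

\pf{} Consider the sites $x_1,\dots,x_n$, with $x_{j+1}=x_j+e_3$, that lie between two consecutive beads. Put
$$\alpha_j=\eta_2(x_j-e_2),\quad\alpha_j'=\eta_1(x_j),\quad\beta_j=\eta_1(x_j-e_1),\quad\beta'_j=\eta_2(x_j).$$
Each triangle on one side of the line has exactly one occupied edge. This gives $\alpha_j+\alpha_j'\le1$, $\alpha_j+\alpha'_{j+1}=1$ for $j<n$, and $\alpha_1'=\alpha_n=0$. Hence $\alpha_j=\1_{j<p}$ and $\alpha'_j=\1_{j>p}$ for some $p\in\{1,\dots,n\}$. On the other side, in the same way, $\beta_j=\1_{j<q}$ and $\beta_j'=\1_{j>q}$.

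The rear bead can pass $x_j$ if and only if $\alpha_j\beta_j=1$, so it has $n^+=\min(p,q)-1$. The front bead has $n^-=n-\max(p,q)$. Since $\Delta h(x_j)=\alpha_j-\alpha_j'+\beta_j-\beta_j'$,
\begin{equation}\label{gap}
\frac12\sum_{j=1}^n\Delta h(x_j)=p+q-n-1=n^+(\hbox{rear})-n^-(\hbox{front}).
\end{equation}
On the other hand, a bead at $(x-e_3,x)$ contributes to $\sum_y(J_y(\eta^y)-J_y(\eta))$ the amount
$$J_{x-e_3}(\eta^{x-e_3})-J_x(\eta)=(n^++1)n^--n^+(n^-+1)=n^--n^+ ,$$
and there are no other contributions. By (\ref{gap}), the sum in the lemma cancels except near the two ends of $I$. What remains at each end is bounded by a constant times the squared total length of the three nearest gaps between beads. Fact 2 bounds its second moment. \qed

\subsection{Proof of Proposition \ref{p:tower}}

Let $\kappa\cdot e_3=0$, and suppose that
$$\delta:=4-2\cos(\kappa\cdot e_1)-2\cos(\kappa\cdot e_2)>0 .$$
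We claim that for $0\le s<t$,
\begin{equation}\label{exact}
m(t,\kappa)-m(s,\kappa)=\frac2\delta\,\big\la J,(e^{-sM_\kappa}-e^{-tM_\kappa})U\big\ra .
\end{equation}
Let $V=\{je_1+le_3:1\le j\le n,\ 1\le l\le n^2\}$, $a(x)=e^{i\kappa\cdot x}\1_V(x)$ and $\Phi=\sum_xa(x)\Delta h(x)$. The function $a$ is constant on each of the $n$ segments that make up $V$. Lemma \ref{l:tower} therefore gives
$$\big\|\nabla^*(a\otimes J)+\tfrac12\Phi\big\|\le Cn .$$
Moreover $\nabla\Phi=(\Delta a)\otimes U$, and $\Delta a=-\delta a$ except at $O(n^2)$ sites. Hence
$$\|\nabla\Phi+\delta\,a\otimes U\|\le Cn .$$
Let $K=(e^{sL}-e^{tL})\Phi$. By the spectral theorem, $\|K\|^2\le(t-s)\|\nabla\Phi\|^2=O(n^3)$. By Lemma \ref{l:boch},
$$\la\Phi,K\ra=\int_s^t\la\nabla\Phi,e^{-uM}\nabla\Phi\ra\,du,\qquad\nabla K=(e^{-sM}-e^{-tM})\nabla\Phi .$$
Since $\frac12\la\Phi,K\ra=-\la a\otimes J,\nabla K\ra+O(n^{5/2})$, we obtain
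$$\frac{\delta^2}2\int_s^t\la a\otimes U,e^{-uM}a\otimes U\ra\,du=\delta\,\big\la a\otimes J,(e^{-sM}-e^{-tM})\,a\otimes U\big\ra+O(n^{5/2}).$$
Divide by $|V|=n^3$ and use (\ref{fourier}). The kernel $|\hat a|^2/|V|$ is a Fej\'er kernel that concentrates at $\kappa$, and $e^{-uM_k}$ is continuous in $k$. Letting $n\to\infty$ proves (\ref{exact}).

By (\ref{exact}), $m(t,\kappa)$ is bounded in $t$. The integrand in (\ref{mrep}) is non-negative and non-increasing. So $m(\infty,\kappa)$ is finite and
$$\|e^{-sM_\kappa}U\|^2=\la U,e^{-2sM_\kappa}U\ra\le\frac{m(\infty,\kappa)}{2s}.$$
Letting $t\to\infty$ in (\ref{exact}), we find
$$m(\infty,\kappa)=\frac{2\nu[J]}\delta,\qquad 0\le m(\infty,\kappa)-m(s,\kappa)\le\frac{2\|J\|\,\nu[J]^{1/2}}{\delta^{3/2}\,s^{1/2}} .$$
Now take $\kappa=\eps k$, so that $\delta\sim2\eps^2(k\cdot e_1)^2$. The second estimate, with $s=\alpha/\eps^2$, gives (\ref{unif}). The first gives (\ref{static}), because (\ref{speed}) yields
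$$\sigma(k)=\pi\big(\cot(\pi\rho_1)+\cot(\pi\rho_2)\big)(k\cdot e_1)^2=(k\cdot e_1)^2/\nu[J] .$$
\qed

\section{Proof of the theorems}\label{s:proof}

\subsection{Proof of Theorem \ref{t:ein}}

Let $k\ne0$ be orthogonal to one of the $e_i$. Comparing (\ref{mcrit}) with (\ref{static}) and (\ref{unif}), we get
$$\mu\int_0^\infty e^{-sA(k)}ds=\frac1{\sigma(k)} .$$
Hence $\mu>0$ and $A(k)=\mu\sigma(k)$. Two quadratic forms on $\R^2$ that agree on three lines are equal. Therefore
\begin{equation}\label{einstein}
A=\mu\sigma ,
\end{equation}
and the theorem follows from (\ref{mcrit}). \qed

\subsection{Proof of Theorem \ref{t:EW}}

Let $\cS_0$ be the set of $\phi\in\cS$ such that $\hat\phi$ has compact support not containing the origin. It is stable under $\cA$ and $e^{t\cA}$. Let $\phi\in\cS_0$ and let $\eps$ be small. By Poisson's formula, $\sum_x\phi_\eps(x)=0$, and the Fourier transform of $\phi_\eps$ on $[-\pi,\pi]^2$ is $\hat\phi(\cdot/\eps)$. In particular
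$$Y^\eps_t(\phi)=G_\phi(\eta_{t/\eps^2})-G_\phi(\eta_0),\qquad\nabla G_\phi=\phi_\eps\otimes U .$$
We shall often use that $\eps^{-2}\la\phi_\eps\otimes\zeta,\phi'_\eps\otimes\zeta'\ra\to(\phi,\phi')\la\zeta,\zeta'\ra$. Define
$$R_\phi=(1-\eps^{-2}L)^{-1}G_{\phi-\cA\phi}.$$

\begin{lemma}\label{l:corr}
For $\phi\in\cS_0$, as $\eps\to0$,
$$\|R_\phi-G_\phi\|\to0,\qquad\|\eps^{-2}LR_\phi-G_{\cA\phi}\|\to0,\qquad\eps^{-1}\|\nabla R_\phi-\phi_\eps\otimes\o^*\|\to0 .$$
\end{lemma}

\pf{} By Lemma \ref{l:boch}(iii), the square of the third quantity is
$$\int|\hat\phi(k)|^2\,\big\|(1+\mu\sigma(k))(1+\eps^{-2}M_{\eps k})^{-1}U-\o^*\big\|^2\frac{dk}{(2\pi)^2}.$$
This tends to $0$ by (\ref{strong}) and (\ref{einstein}). Next, note that $(-\cA\phi,\phi')_*=\mu(\phi,\phi')$. For $\phi'\in\cS_0$, the equation for $R_\phi$ and Fact 3 give
$$\la R_\phi,G_{\phi'}\ra=\la G_{\phi-\cA\phi},G_{\phi'}\ra-\eps^{-2}\la\nabla R_\phi,\nabla G_{\phi'}\ra\longrightarrow(\phi,\phi')_* ,$$
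since $\la\o^*,U\ra=\mu$. In the same way, since $\|\o^*\|^2=\mu$,
$$\|R_\phi\|^2=\la R_\phi,G_{\phi-\cA\phi}\ra-\eps^{-2}\|\nabla R_\phi\|^2\longrightarrow(\phi,\phi)_* .$$
The first claim follows. The second follows from it, because $\eps^{-2}LR_\phi=R_\phi-G_{\phi-\cA\phi}$. \qed

\medskip
We now prove the theorem, working under $\P$ until the last step.

{\sl Step 1: martingales.} For real $\zeta\in\cH$, put $\tilde\zeta(\eta)=\zeta(\eta)-\zeta(\eta^0)$. For a continuous path $(g_s)$ in $\cS$, let
$$\cM^\eps_t(g,\zeta)=\sum_x\int_0^{t/\eps^2}\eps^2g_{\eps^2s}(\eps x)\,(\tau_x\tilde\zeta)(\eta_{s-})\,(dN_x(s)-ds).$$
We have $\nu[\tilde\zeta\tilde\zeta']=2\la\zeta,\zeta'\ra$. By the spatial ergodic theorem, applied at each fixed time, the predictable bracket of $\cM^\eps(g,\zeta)$ and $\cM^\eps(g',\zeta')$ converges in $L^1$ to
\begin{equation}\label{bracket}
2\la\zeta,\zeta'\ra\int_0^t(g_s,g'_s)\,ds .
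\end{equation}
For bounded $\zeta$ the jumps are $O(\eps^2)$. By the martingale central limit theorem \cite[Theorem 7.1.4]{EK}, any finite family of these martingales converges to a centred Gaussian family with covariances (\ref{bracket}). This remains true if $\P$ is multiplied by uniformly bounded densities that depend on $\eta_0$. So the limit is independent of $H_0$. The $L^2$ isometry extends these conclusions to all real $\zeta\in\cH$.

{\sl Step 2: finite-dimensional distributions.} Fix $t$ and $\phi\in\cS_0$, and let $g_s=e^{(t-s)\cA}\phi$. Apply It\^o's formula to $R_{g_s}(\eta_{s/\eps^2})$. It is valid for local functions, and extends to the domain of $L$ because they form a core. The drift is $\eps^{-2}LR_{g_s}-R_{\cA g_s}$. The martingale part is the stochastic integral of Step 1 with the form $\nabla R_{g_s}$ in place of $(g_s)_\eps\otimes\zeta$.

By Lemma \ref{l:corr}, the drift tends to $0$ and $\nabla R_{g_s}$ may be replaced by $(g_s)_\eps\otimes\o^*$. The errors are bounded uniformly in $s$ and $\eps$, by Fact 3 and the bound $\|R_g\|+\eps^{-1}\|\nabla R_g\|\le2\|G_{g-\cA g}\|$. Hence, in $L^2(\P)$,
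\begin{equation}\label{decomp}
Y^\eps_t(\phi)=G_{e^{t\cA}\phi-\phi}(\eta_0)+\cM^\eps_t(g,\o^*)+o(1).
\end{equation}
By Step 1 and Fact 3, the finite-dimensional distributions converge to those of (\ref{limit}) with $f=0$.

By (\ref{var}), $\limsup_\eps\E[Y^\eps_t(\phi)^2]\le Ct\,(\phi,\phi)$ for every $\phi\in\cS$, and the limit satisfies the same bound. The space $\cS_0$ is dense in $L^2(\R^2)$. It is also dense, for the norm $(\cdot,\cdot)_*^{1/2}$, among Schwartz functions of zero integral. So the convergence extends to all the test functions of the theorem.

{\sl Step 3: tightness.} Let $\cN^*$ be the martingale $\cN$ of the process reversed at time $T$. Then
$$2X_t(a)=\cN_t(a)-\cN^*_T(a)+\cN^*_{T-t}(a),$$
which is the Lyons--Zheng decomposition \cite{LZ}. Take $a=\phi_\eps$ and rescale time by $\eps^{-2}$. Both martingales converge to Brownian motions by Step 1. So $Y^\eps(\phi)$ is tight, with continuous limits.

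{\sl Step 4: the force.} Take $F=f_\eps$ and the time $T/\eps^2$ in (\ref{girs}). The remainder is $O(\eps^2)$, and $\cN_{T/\eps^2}(f_\eps)=\cM^\eps_T(f,U)$. Thus the logarithm of the density converges, jointly with the variables above, to a Gaussian variable whose mean is minus half its variance. The laws $\P^{f_\eps}$ and $\P$ on this time interval are therefore contiguous. Tightness and the approximations of Step 2 carry over. By Le Cam's third lemma \cite[Chapter 6]{vdV}, the Gaussian limit is shifted by its covariance with the limit of $\frac12\cM^\eps_T(f,U)$. This covariance is zero for $H_0$. For the martingale in (\ref{decomp}) it equals, by (\ref{bracket}),
$$\la U,\o^*\ra\int_0^t(f,g_s)\,ds=\mu\int_0^t(f,e^{s\cA}\phi)\,ds .$$
This is the drift in (\ref{limit}). \qed

\section{Extension to general flip rates}\label{s:ext}

Let $c$ be a strictly positive local function with $c(\eta^0)=c(\eta)$. Consider the dynamics in which $x$ flips at rate $\tau_xc$, and call its generator $L_c$. The measure $\nu$ is still reversible, but the dynamics need not be monotone and Lemma \ref{l:boch} has no direct analogue. We shall deduce its scaling limit from the case $c=1$.

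In this section all functions are real, and $L$, $M$, $\o^*$, $\mu$, $\cA$ and $R_\phi$ keep their meaning for $c=1$. For local $g$, let $\mathrm dg=\sum_x\nabla_0(\tau_xg)\in\cH$; the sum is finite. Let $\cX$ be the closure of the set of these functions. Define $\mu_c$ by the variational formula of \cite{Sp}:
\begin{equation}\label{varf}
\mu_c=\inf_{g\ \rm local}\ \nu\big[c\,(U+\mathrm dg)^2\big].
\end{equation}

\begin{theorem}
We have $\mu_1=\mu$ and $\mu_c>0$. Theorem \ref{t:EW} holds for the dynamics $L_c$, with $\mu_c$ in place of $\mu$.
\end{theorem}

For $\phi\in\cS_0$ and local $g$, let $\Gamma=\sum_x\phi_\eps(x)\,\tau_x(g-\nu[g])$. By the ergodic theorem and the smoothness of $\phi$,
\begin{equation}\label{Gamma}
\|\Gamma\|\to0,\qquad\eps^{-1}\|\nabla\Gamma-\phi_\eps\otimes\mathrm dg\|\to0 .
\end{equation}
Let $\cY$ be the closed subspace of those $\gamma\in\cH$ such that, for every $\phi\in\cS_0$,
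$$\sup\big\{|\la\phi_\eps\otimes\gamma,\nabla K\ra|\ :\ K\hbox{ local},\ \|\nabla K\|\le1\big\}=o(\eps).$$
The same bound then holds for all $K$ in the domain of the Dirichlet form.

\begin{lemma}\label{l:hodge}
We have the orthogonal decomposition $\cH=\R\o^*\oplus\cX\oplus\cY$, and $U-\o^*\in\cX$.
\end{lemma}

\pf{} Taking for $K$ multiples of $G_\phi$, $R_\phi$ and $\Gamma$ shows that $\cY$ is orthogonal to $U$, $\o^*$ and $\cX$. Next, by Lemma \ref{l:corr} and (\ref{Gamma}),
$$(\phi,\phi)\,\la\o^*,\mathrm dg\ra=\lim\eps^{-2}\la\nabla R_\phi,\nabla\Gamma\ra=-\lim\la\eps^{-2}LR_\phi,\Gamma\ra=0 .$$
So $\o^*\perp\cX$.

Let $\zeta\in\cH$ be local, $g=-\tilde\zeta$ and $\o=\phi_\eps\otimes\zeta$. By Lemma \ref{l:boch}(ii), $M\o-\nabla\nabla^*\o$ is orthogonal to every gradient. We have $\nabla^*\o=\Gamma$, so this form differs from $\phi_\eps\otimes(M_0\zeta-\mathrm dg)$ by $o(\eps)$ in norm. Hence $M_0\zeta-\mathrm dg\in\cY$. Local functions are a core for $M_0$, so $\cX\oplus\cY$ contains the closure of the range of $M_0$. By Lemma \ref{l:PF}, and since $\mu>0$, this closure is the orthogonal complement of $\o^*$. The last claim follows from $U\perp\cY$ and $\o^*=\Pi U$. \qed

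\pf{ of the theorem} By the lemma, $\mu_1=\|\o^*\|^2=\mu$, and so $\mu_c\ge\mu\min c>0$. Let $\o^c\in U+\cX$ be the minimizer in (\ref{varf}). Then $c\,\o^c\perp\cX$, which gives
$$\la\o^c,c\,\o^c\ra=\la U,c\,\o^c\ra=\mu_c .$$
By the lemma again,
$$c\,\o^c=\frac{\mu_c}\mu\,\o^*+\gamma\qquad\hbox{with }\gamma\in\cY .$$
Let $\cA_c=\mu_c\sigma(\partial)$ and $R^c_\phi=(1-\eps^{-2}L_c)^{-1}G_{\phi-\cA_c\phi}$. We claim that Lemma \ref{l:corr} holds with $L_c$, $\cA_c$, $R^c_\phi$ and $\o^c$.

Given $\delta>0$, choose a local $g$ with $\|\o^c-\o^*-\mathrm dg\|\le\delta$, and put $R'=R_\phi+\Gamma$. Write $\|K\|_1^2=\|K\|^2+\eps^{-2}\|\nabla K\|^2$, and let $c$ act on one-forms by multiplying the component at $x$ by $\tau_xc$. By Lemma \ref{l:corr} and (\ref{Gamma}), the following equalities hold up to errors at most $(C\delta+o(1))\|K\|_1$, uniformly in $K$:
\begin{align*}
\la R',K\ra+\eps^{-2}\la c\nabla R',\nabla K\ra
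&\simeq\la G_\phi,K\ra+\eps^{-2}\la\phi_\eps\otimes c\,\o^c,\nabla K\ra\\
&\simeq\la G_\phi,K\ra+\frac{\mu_c}\mu\,\eps^{-2}\la\nabla R_\phi,\nabla K\ra\\
&\simeq\la G_{\phi-\cA_c\phi},K\ra .
\end{align*}
The function $R^c_\phi$ satisfies the resulting equation exactly. Taking $K=R'-R^c_\phi$ gives $\|R'-R^c_\phi\|_1\le C\delta+o(1)$. Since $\delta$ is arbitrary, the claim follows.

Steps 1 to 4 of the proof of Theorem \ref{t:EW} now apply. The clock $N_x$ has intensity $\tau_xc$, and $\la\zeta,c\,\zeta'\ra$ replaces $\la\zeta,\zeta'\ra$ in (\ref{bracket}). The bound $\E[X_t(a)^2]\le\E[\cN_t(a)^2]$ used in Step 2 still holds, by time reversal. The noise has strength $\la\o^c,c\,\o^c\ra$ and the force is multiplied by $\la U,c\,\o^c\ra$. Both equal $\mu_c$. \qed

\end{document}
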